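\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{conj}{Conjecture}
\newcommand{\bs}{{\scriptstyle \blacksquare}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\re}{\mathbf{e}}
\newcommand{\rf}{\mathbf{f}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\claim}[1]{\bigskip\noindent{\bf Claim #1.}}
\newcommand{\pf}{\medskip\noindent{\it Proof.} }

\title{Partitioning hypergraphs into two independent sets:\\ a power improvement for Property B}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Radhakrishnan and Srinivasan proved that for large $k$, the vertices of every $k$-uniform hypergraph with at most $0.7\sqrt{k/\log k}\cdot 2^k$ edges can be partitioned into two independent sets. Erd\H{o}s and Lov\'asz suggested that the true threshold has order $k2^k$, but the exponent $1/2$ has been passed only under additional hypotheses, such as linearity. We pass it for all hypergraphs, showing that $k^{0.52}\,2^k$ edges can be allowed. The proof uses a non-uniform random coloring, which supplies the control of intersections that sparsity hypotheses usually provide.
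\end{abstract}

\section{Introduction}

A set of vertices of a hypergraph $H$ is {\em independent} if it includes no edge. We say that $H$ is {\em $2$-colorable}, or has {\em Property B}, if its vertex set is the union of two independent sets. Let $m(k)$ be the least number of edges in a $k$-uniform hypergraph which is not $2$-colorable. The problem of estimating $m(k)$ goes back to Erd\H{o}s and Hajnal~\cite{EH}, and it is one of the standard tests of the probabilistic method~\cite{AS}.

\medskip

Random sampling can be beaten when a hypergraph has no short cycles. For independent sets this is the theorem of Ajtai, Koml\'os, Pintz, Spencer and Szemer\'edi~\cite{AKPSS}. Verstraete and Wilson~\cite{VW} gave a short proof for hypergraphs without $2$-cycles and $3$-cycles, by applying Shearer's method to a non-uniform distribution on independent sets. Dhawan, Methuku and Vo~\cite{DMV} have since proved their conjecture on the leading constant for linear hypergraphs, in the stronger form of a partition into independent sets. For two colors and large uniformity, Kozik and Shabanov~\cite{KS} showed that a linear $k$-uniform hypergraph is $2$-colorable if each edge meets at most $c_0k2^k$ others, where $c_0>0$ is absolute.

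\medskip

Much less is known with no assumption on cycles. A uniformly random coloring gives $m(k)\geq 2^{k-1}$, and Erd\H{o}s~\cite{E2} proved $m(k)=O(k^22^k)$. Erd\H{o}s and Lov\'asz~\cite{EL} suggested that $k2^k$ is the correct order. Beck~\cite{B} introduced random recoloring and obtained $m(k)\geq k^{1/3-o(1)}2^k$, and Radhakrishnan and Srinivasan~\cite{RS} refined his method to prove
\begin{equation}\label{rs}
m(k)\geq 0.7\sqrt{\frac{k}{\log k}}\cdot 2^k
\end{equation}
for large $k$. Cherkashin and Kozik~\cite{CK} found a second proof, based on the greedy algorithm of Pluh\'ar~\cite{P}. To our knowledge the order of magnitude in (\ref{rs}) has not been improved. We improve it by a power of $k$:

\begin{theorem}\label{main}
Let $c<23/44$. If $k$ is large enough, then every $k$-uniform hypergraph with at most $k^c\,2^k$ edges is $2$-colorable. In particular, for all large $k$,
\begin{equation}
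m(k)>k^{0.52}\cdot 2^k.
\end{equation}
\end{theorem}

From~\cite{VW} we take the strategy of changing the distribution so as to control a statistic of the shadow, which here is the number of pairs that an edge has inside a given set. The last step of the proof is the recoloring of~\cite{B,RS}, modified to skip vertices whose recoloring would do immediate harm. The benefit of balanced colorings on small vertex sets was used by Erd\H{o}s~\cite{E3}. Claim 4 rests on the pinning argument of Montanari~\cite{M} and Raghavendra and Tan~\cite{RT}, which we prove in the form needed.

By the argument of Erd\H{o}s, Rubin and Taylor~\cite{ERT}, Theorem \ref{main} also shows that for large $n$ the list chromatic number of $K_{n,n}$ is at most $\log_2n-0.52\log_2\log_2n$: one $2$-colors the hypergraph formed by the $2n$ lists, and gives one class to each side. The bound (\ref{rs}) gives $1/2-o(1)$ in place of $0.52$.

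\bigskip

{\bf Notation and terminology.} Logarithms are natural unless a base is shown, and $o(1)$ refers to $k\to\infty$. We write $x\lesssim y$ if $x\leq(\log k)^Cy$ for a constant $C$ depending only on $c$. For a function $h$ on vertices and a set $e$, let $h(e)=\sum_{u\in e}h(u)$. Sums over $u,v$ run over ordered pairs and include $u=v$ unless stated otherwise. We use the Chernoff--Hoeffding bounds and basic properties of entropy freely.

\section{A Non-Uniform Distribution on Colorings}

The discussion in this section is informal, and the proof does not depend on it. Suppose $H$ has $M2^k$ edges. Color uniformly at random, and try to repair each monochromatic edge by changing the color of one vertex. Call a vertex {\em critical} if changing its color creates a new monochromatic edge. The expected number of pairs consisting of a red edge $e$ and an edge which is blue except for one vertex of $e$ is $O(M^2)$. Choosing the vertex of $e$ at random therefore produces $O(M^2/k)$ failures, and this is the source of the exponent $1/2$.

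On average only $O(M)$ of the $k$ vertices of $e$ are critical, so we would like to choose a vertex which is not. The danger is that the critical vertices fill up a few of the monochromatic edges. Suppose this happens to $e$, and resample the colors on $e$. We then see about $k$ blue edges, which cover a set $X$ of about $k^2$ vertices. The new coloring carries no information about $e$, and yet $X$ contains a constant proportion of $e$. So many potential red edges and many potential blue edges crowd into a common set of size about $k^2$. Two such edges meet with constant probability, and one expects them to meet {\em twice} with constant probability.

Double intersections can be made rare. If we first color all but a proportion $1/L$ of the vertices, then a potential red edge and a potential blue edge can both survive only if their common vertices are uncolored. This has probability $1/L$ for a single intersection, but $1/L^2$ for a double one.

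It remains to justify the expectation above, which is false in general: a row and a column of a grid meet exactly once, and there are recursive examples with many more edges. In these examples, there are sets $Y$ inside which the edges have unusually many pairs. Coloring exactly half of such a set red lowers the expected number of monochromatic edges. We do this until no such set is left. Each step pays for the vertices it uses, so the edges stay long, and the sets are large, so double intersections stay rare. The key estimate, Claim 5, shows that after this process crowding does force double intersections.

\section{Proof of Theorem \ref{main}}

\subsection{Definition of parameters}

We may assume $c>1/2$. Let $H$ be $k$-uniform with at most $k^c2^k$ edges, and set
\begin{equation}\label{par}
\ell=\log k,\quad L=k^{1/11},\quad K=\frac kL=L^{10},\quad M=k^c\ell,\quad \varepsilon=\frac1{\ell^2},\quad p=\frac{\ell}{K}.
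\end{equation}
Let $\eta=23/22-2c>0$ and $b=\lceil 3/\eta\rceil$. Note that
\begin{equation}\label{eta}
\frac{M^2}{KL^{3/2}}=\ell^2k^{-\eta}.
\end{equation}

Each edge $g$ gives a {\em red constraint}, that $g$ is not entirely red, and a {\em blue constraint}, that $g$ is not entirely blue. Given a partial coloring, the red constraint of $g$ is {\em live} if no vertex of $g$ is blue. We then identify it with the set $e$ of uncolored vertices of $g$, and give it weight $w(e)=2^{-|e|}$. Blue constraints are treated symmetrically, and constraints which are not live have weight zero. Different constraints are kept distinct even if they have the same uncolored vertices.

We add an unlimited supply of isolated uncolored vertices, so that a set of uncolored vertices can always be enlarged. All sets $Y$ below are finite and consist of uncolored vertices.

\subsection{The partial coloring}

Call $Y$ {\em admissible} if $|Y|$ is even and at least $10K$. To {\em balance} $Y$ is to color a uniformly random half of it red and the other half blue. Let $\pi(j,n)$ be $2^j$ times the probability that $j$ given vertices become red when a set of size $n$ is balanced.

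\claim{1} Suppose an admissible set $Y$ of size $n$ is balanced.
\begin{itemize}
\item[(a)] The expected new weight of a constraint $e$ is $\pi(|e\cap Y|,n)w(e)$, and $\pi(j,n)\leq\exp(-j(j-1)/2n)$.
\item[(b)] If $e$ is a red constraint, $f$ is a blue constraint and $|e|,|f|\leq 2K$, then the expected new value of $w(e)w(f)$ is at most $\exp(|e\cap Y|/6K)\,w(e)w(f)$.
\end{itemize}

\pf The first statement in (a) holds by definition. We have $\pi(j,n)=0$ for $j>n/2$, and otherwise
\[ \pi(j,n)=\prod_{i=0}^{j-1}\frac{n-2i}{n-i}\leq\prod_{i=0}^{j-1}\Bigl(1-\frac in\Bigr).\]
In (b), the product becomes zero if $e\cap f\cap Y\neq\emptyset$. Otherwise expose the vertices of $e\cap Y$ and $f\cap Y$ alternately until one of these sets is exhausted, and then expose the rest. Suppose $s$ pairs have received the colors red and blue respectively. The next vertex of $e$ is red with probability $1/2$, and given this, the next vertex of $f$ is blue with probability
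\[ \frac{n/2-s}{n-2s-1}\leq\frac12\Bigl(1+\frac1{6K}\Bigr).\]
Each unpaired vertex receives the color of its constraint with conditional probability at most $1/2$. There are at most $|e\cap Y|$ pairs, which gives (b). $\bs$

\claim{2} Let $\lambda=M\ell^7/K^2$. There is a partial coloring whose live constraints can be split into families $\cC$ and $\cD_0$ with the following properties.
\begin{itemize}
\item[(a)] $\cC$ has total weight at most $M$, and $(1-2\varepsilon)K\leq|e|\leq(1+\varepsilon)K$ for all $e\in\cC$.
\item[(b)] Summing over red $e\in\cC$ and blue $f\in\cC$,
\[ \sum w(e)w(f)|e\cap f|\leq\frac{M^2}{L},\qquad \sum w(e)w(f)|e\cap f|(|e\cap f|-1)\leq\frac{M^2}{L^2}.\]
\item[(c)] $\sum_{e\in\cC}w(e)\bigl(1-\pi(|e\cap Y|,|Y|)\bigr)\leq\lambda|Y|$ for every admissible $Y$.
\item[(d)] $\sum_{e\in\cD_0}w(e)(1+p)^{|e|}\leq1/k$.
\end{itemize}

\pf Put each vertex of $H$ in a set $Z$ independently with probability $1/L$, and color the other vertices of $H$ independently and uniformly. Given $Z$, every constraint has expected weight $2^{-k}$. Call a constraint {\em typical} if its edge has between $(1-\varepsilon)K$ and $(1+\varepsilon)K$ vertices in $Z$. Now, as long as some admissible $Y$ satisfies
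\[ \sum_{e\ \mathrm{typical}}w(e)\bigl(1-\pi(|e\cap Y|,|Y|)\bigr)>\lambda|Y|,\]
balance one such set. Each of these sets contains a vertex of $H$, so the process stops, after balancing $Y_1,\dots,Y_s$ say. Let $\cC$ consist of the live typical constraints whose edges have at most $\varepsilon K$ vertices in $\bigcup Y_i$, and let $\cD_0$ consist of the other live constraints. Then (c) and the size bounds in (a) always hold. We show that the rest holds with probability $1-o(1)$.

By Claim 1(a), the weight of every constraint is a supermartingale during the balancing, and step $i$ lowers the expected total weight by at least $\lambda|Y_i|$. The expected total weight before balancing is at most $2k^c$. So the same is true at the end, and $\E\sum|Y_i|\leq2k^c/\lambda=2K^2/\ell^8$. By Markov's inequality, with probability $1-o(1)$ the final total weight is at most $M$ and
\begin{equation}\label{budget}
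\sum_i|Y_i|\leq K^2/\ell^7.
\end{equation}

For (b), let $g,g'$ be edges with $j$ common vertices, and consider the product of the weights of the red constraint of $g$ and the blue constraint of $g'$. Before balancing, this product vanishes unless $g\cap g'\subseteq Z$, and its expectation is $4^{-k}L^{-j}$. If both constraints are typical, then by Claim 1(b) the whole balancing process multiplies its expectation by at most $\exp(2K/6K)<2$. If both are live at the end, their intersection is still $g\cap g'$. Since $jL^{-j}\leq1/L$ and $j(j-1)L^{-j}\leq2/L^2$, the sums in (b) have expectations at most $2k^{2c}/L$ and $4k^{2c}/L^2$. Markov's inequality gives (b).

For (d), the constraints which are not typical have expected total weight at most $4k^c\exp(-\varepsilon^2K/3)$, and each has $(1+p)^{|e|}\leq\exp(\ell L)$. Their expected contribution is $o(1/k)$. Next consider a typical constraint whose edge has $j_i$ vertices in $Y_i$. By Claim 1(a), its weight multiplied by $\exp(\sum_ij_i(j_i-1)/2|Y_i|)$ is a supermartingale. If $\sum j_i>\varepsilon K$ and (\ref{budget}) holds, then by Cauchy--Schwarz,
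\[ \sum_i\frac{j_i(j_i-1)}{|Y_i|}\geq\frac{(\varepsilon K)^2}{K^2/\ell^7}-\frac{2K}{10K}\geq\ell^3-1.\]
Typical constraints have $(1+p)^{|e|}\leq k^2$, so their expected contribution to (d) on the event (\ref{budget}) is at most $2k^{c+2}\exp(-(\ell^3-1)/2)=o(1/k)$. Markov's inequality gives (d). $\bs$

\bigskip

Fix this partial coloring. We next set aside constraints which are concentrated on small sets. For $T=\ell$ and then for $T=\ell L^2$, do the following. As long as there is a nonempty $Y$ such that the remaining $e\in\cC$ with $|e\cap Y|\geq T\sqrt{|Y|}$ have total weight at least $\exp(-T^2/10)$, remove these constraints and {\em record} the pair $(Y,T)$. For each $T$, at most $M\exp(T^2/10)$ pairs are recorded. Let $\cD_1$ be the family of removed constraints, and let $\cA$ and $\cB$ be the remaining red and blue constraints of $\cC$.

Let $\re$ be a random set, equal to $e\in\cA$ with probability $w(e)/M$, and empty with the remaining probability. Define $\rf$ from $\cB$ in the same way, independently of $\re$. By Claim 2(b),
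\begin{equation}\label{cross}
\E|\re\cap\rf|\leq L^{-1},\qquad \E\,|\re\cap\rf|(|\re\cap\rf|-1)\leq L^{-2}.
\end{equation}
For $T\in\{\ell,\ell L^2\}$ and every nonempty $Y$, the construction gives
\begin{equation}\label{spread}
\Pr\bigl(|\re\cap Y|\geq T\sqrt{|Y|}\bigr)\leq\exp(-T^2/10).
\end{equation}
This statement, and all those below, also hold with the two colors exchanged.

\claim{3} Every finitely supported function $h\geq0$ on the uncolored vertices satisfies
\[ \E\,h(\re)^2\lesssim\|h\|_\infty^2+\|h\|_1^2/K^2.\]

\pf Let $Y$ be admissible, of size $n$. If $2\leq j<\ell\sqrt n$ and $x=j^2/4n$, then Claim 1(a) gives $1-\pi(j,n)\geq1-\exp(-x)\geq x/(1+x)\geq x/\ell^2$. Thus $j^2\leq4n\ell^2(1-\pi(j,n))$. Using Claim 2(c) for these $j$ and (\ref{spread}) for larger $j$,
\[ \E|\re\cap Y|^2\leq1+\frac{4\ell^2\lambda n^2}{M}+4K^2\exp(-\ell^2/10)\lesssim1+\frac{n^2}{K^2}.\]
Any $Y$ lies in an admissible set of size at most $|Y|+11K$, so $(\E|\re\cap Y|^2)^{1/2}\lesssim1+|Y|/K$ for all $Y$. Now write $h(\re)=\int_0^{\|h\|_\infty}|\re\cap\{h>s\}|\,ds$ and apply Minkowski's inequality. $\bs$

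\subsection{The upper bound on crowding}

Let $V^*$ be the set of vertices $u$ for which $\Pr(u\in\re)$ and $\Pr(u\in\rf)$ are both at least $k^{-3}$. Then $|V^*|\leq2Kk^3\leq k^4$. We first approximate the distribution of pairs in $\re$ by a mixture of product distributions.

Suppose $S$ is a random variable jointly distributed with $\re$. Define
\[ U_S=\{u\in V^*:\Pr(u\in\re\mid S)\geq L^{-5}\},\qquad \re'=\re\cap U_S,\qquad \re^\circ=(\re\cap V^*)\setminus U_S,\]
and
\[ \alpha_S(u)=\Pr(u\in\re^\circ\mid S),\qquad A(u,v)=\Pr(u,v\in\re^\circ),\qquad \tilde A(u,v)=\E\,\alpha_S(u)\alpha_S(v).\]
Note that $\|\alpha_S\|_\infty\leq L^{-5}$ and $\|\alpha_S\|_1\leq2K$. Let $D_A=(A^{1/2}-\tilde A^{1/2})^2$, entry by entry.

\claim{4} The random variable $S$ can be chosen so that
\begin{equation}\label{pin}
\sum_{u,v}D_A(u,v)\lesssim\frac{K^2}{L^4}\qquad\mbox{and}\qquad\Pr\Bigl(|\re'|>\frac{2\ell^2K}{L}\Bigr)\leq k^{-10}.
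\end{equation}

\pf Given $\re$, let $z_1,z_2,\dots$ be independent, each equal to any given vertex of $\re\cap V^*$ with probability $1/2K$, and equal to a dummy symbol otherwise. Write $\mathsf H$ for entropy. By exchangeability, the conditional mutual information of $z_{j+1}$ and $z_{j+2}$ given $z_1,\dots,z_j$ is
\[ I_j=\mathsf H(z_{j+1}\mid z_1,\dots,z_j)-\mathsf H(z_{j+2}\mid z_1,\dots,z_{j+1}).\]
These terms telescope, and $\mathsf H(z_1)\leq5\ell$. So $I_j\leq5\ell/L^4$ for some $0\leq j\leq L^4$. Let $S=(z_1,\dots,z_j)$.

The relative entropy of two distributions $\mu,\nu$ is at least $\sum(\sqrt\mu-\sqrt\nu)^2$. Apply this, given $S$, to the joint law of $(z_{j+1},z_{j+2})$ and the product of its marginals. Keeping only the terms with $u,v\in V^*\setminus U_S$, we obtain
\[ \E\sum_{u,v}\Bigl(\sqrt{\Pr(u,v\in\re^\circ\mid S)}-\sqrt{\alpha_S(u)\alpha_S(v)}\Bigr)^2\leq4K^2I_j.\]
The function $(\sqrt x-\sqrt y)^2$ is jointly convex, so the first part of (\ref{pin}) follows.

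Let $T=\ell L^2$ and $\delta=\exp(-T^2/20)$. There are at most $\exp(5\ell L^4)$ values of $S$, so those of probability less than $\delta$ have total probability at most $k^{-11}$. Fix any other value, with $U_S\neq\emptyset$. By (\ref{spread}), the conditional probability that $|\re'|\geq T\sqrt{|U_S|}$ is at most $\delta^2/\delta=\delta$. Therefore
\[ L^{-5}|U_S|\leq\E(|\re'|\mid S)\leq T\sqrt{|U_S|}+2K\delta\leq2T\sqrt{|U_S|}.\]
This gives $T\sqrt{|U_S|}\leq2T^2L^5=2\ell^2K/L$, and the second part follows. $\bs$

\bigskip

Fix this $S$. Make the same construction for $\rf$, independently, and denote the resulting objects by $\rf'$, $\rf^\circ$, $\beta$, $B$, $\tilde B$ and $D_B$. Here $\beta$ is the random function corresponding to $\alpha_S$. The sum $\sum_{u\neq v}A(u,v)B(u,v)$ counts double intersections, and is at most $L^{-2}$ by (\ref{cross}). The key point is that it remains small when $B$ is replaced by $\tilde B$.

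\claim{5} $\sum_{u,v}A(u,v)\tilde B(u,v)\lesssim L^{-2}$.

\pf By Claim 3 and Jensen's inequality, each $\kappa\in\{A,\tilde A,B,\tilde B\}$ satisfies
\begin{equation}\label{kernel}
\sum_{u,v}\kappa(u,v)h(u)h(v)\lesssim\|h\|_\infty^2+\|h\|_1^2/K^2\qquad\mbox{for all }h\geq0.
\end{equation}
In what follows, products and powers of kernels are taken entry by entry. Taking $\kappa=\tilde B$ and $h=\beta$ in (\ref{kernel}) and averaging gives $\sum\tilde B^2\lesssim1$. Next let $h$ be the product of two independent copies of $\beta$. Then
\[ \E\,h(u)h(v)=\tilde B(u,v)^2,\qquad\|h\|_\infty\leq L^{-10}=1/K,\qquad\E\|h\|_1^2=\sum\tilde B^2\lesssim1.\]
Applying (\ref{kernel}) to this $h$, and arguing in the same way for $\tilde A$, we get
\begin{equation}\label{third}
\sum A\tilde B^2\lesssim K^{-2}\qquad\mbox{and}\qquad\sum\tilde B\tilde A^2\lesssim K^{-2}.
\end{equation}

Let $\zeta=L^2/K^2$. At every pair $(u,v)$ we have
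\begin{equation}\label{pointwise}
A\tilde B\leq4AB+8\zeta(D_A+D_B)+\zeta^{-1}(A\tilde B^2+2\tilde B\tilde A^2).
\end{equation}
This is clear if $\tilde B\leq4B$ or $\tilde B>\zeta$. Otherwise $\tilde B\leq\min\{\zeta,4D_B\}$. Since $A\leq2\tilde A+2D_A$, we then have $A\tilde B\leq2\tilde A\tilde B+2\zeta D_A$. Finally $\tilde A\tilde B\leq4\zeta D_B$ if $\tilde A\leq\zeta$, and $\tilde A\tilde B\leq\tilde B\tilde A^2/\zeta$ if $\tilde A>\zeta$. This proves (\ref{pointwise}).

Summing (\ref{pointwise}) over $u\neq v$, and using (\ref{cross}), (\ref{pin}) and (\ref{third}),
\[ \sum_{u\neq v}A\tilde B\lesssim\frac1{L^2}+\frac{\zeta K^2}{L^4}+\frac1{\zeta K^2}=\frac3{L^2}.\]
On the diagonal, $\tilde B(u,u)\leq L^{-5}\Pr(u\in\rf)$, so these terms contribute at most $L^{-5}\E|\re\cap\rf|\leq L^{-6}$. $\bs$

\bigskip

We deduce that blue constraints seldom crowd into the union of a random family of red constraints. Let $N=K\sqrt L$.

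\claim{6} Let $\cY$ be a random subfamily of $\cA$, independent of $\rf$, such that $\Pr(e\in\cY)\leq\rho\,w(e)$ for all $e\in\cA$. Let $X$ be the union of the members of $\cY$. Then
\[ \E\bigl(|\rf\cap X|^2\,\one_{|\cY|\leq N}\bigr)\lesssim\rho M\cdot KL^{-3/2}.\]

\pf We may take $(\rf,\rf',\rf^\circ)$ independent of $\cY$. For each $e\in\cA$, independently of everything else, sample $(e',e^\circ)$ from the conditional law of $(\re',\re^\circ)$ given $\re=e$. Let $X'$ and $X^\circ$ be the unions of the sets $e'$ and $e^\circ$ over $e\in\cY$. Then $\E|\cY|\leq\rho M$, and $\Pr(u\in X)\leq\rho M\Pr(u\in\re)$ for every $u$. We have
\[ |\rf\cap X|\leq|(\rf\cap X)\setminus V^*|+|\rf'\cap X|+|\rf\cap X'|+|\rf^\circ\cap X^\circ|,\]
and it suffices to bound the mean square of each term on the event $|\cY|\leq N$.

The first has mean square at most
\[ 2K\rho M\sum_{u\notin V^*}\Pr(u\in\re)\Pr(u\in\rf)\leq2K\rho M\cdot4Kk^{-3}\leq\rho M.\]
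For the second, (\ref{pin}) and (\ref{cross}) give
\[ \E|\rf'\cap X|^2\leq\frac{2\ell^2K}{L}\,\E|\rf\cap X|+4K^2k^{-10}\,\E|\cY|\lesssim\rho M\cdot\frac K{L^2}.\]
For the third, the probability that some $e\in\cY$ has $|e'|>2\ell^2K/L$ is at most $\rho Mk^{-10}$, and this event contributes at most $\rho M$. Outside it, $|X'|\lesssim|\cY|K/L$. Claim 3 then bounds the mean of $|\rf\cap X'|^2$ over $\rf$ by
\[ \lesssim\one_{\cY\neq\emptyset}+|\cY|^2/L^2\leq|\cY|(1+N/L^2).\]
So the third term contributes $\lesssim\rho M\cdot KL^{-3/2}$.

For the fourth, let $N_0=K/L^2$. If $|\cY|\leq N_0$, then $|X^\circ|\leq2K|\cY|$, and Claim 3 bounds the mean over $\rf$ by $\lesssim|\cY|^2\leq N_0|\cY|$. This case contributes $\lesssim\rho MN_0$. If $N_0<|\cY|\leq N$, we use $B\leq2\tilde B+2D_B$ and Cauchy--Schwarz. The mean over $\rf$ is
\[ \sum_{u,v\in X^\circ}B(u,v)\leq2\,\E_\beta\,\beta(X^\circ)^2+2\sum D_B\leq2N\sum_{e\in\cY}\E_\beta\,\beta(e^\circ)^2+2\sum D_B.\]
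Since $\Pr(|\cY|>N_0)\leq\rho M/N_0$, Claims 4 and 5 show that this case contributes at most
\[ 2N\rho M\sum A\tilde B+\frac{2\rho M}{N_0}\sum D_B\lesssim\rho M\Bigl(\frac N{L^2}+\frac K{L^2}\Bigr)\lesssim\rho M\cdot KL^{-3/2}.\]
This proves Claim 6. $\bs$

\subsection{The upper bound on critical vertices}

Give each uncolored vertex $v$ a uniformly random {\em initial color} and a uniformly random {\em time} $t_v\in[0,1]$, all independently. We call the color and the time of $v$ its {\em label}. Let $0\leq t\leq p$, and let $e$ be a member of $\cA\cup\cB$, possibly with two vertices removed. Since $Kt\leq\ell$, Claim 2(a) gives
\begin{equation}\label{time}
(1+t)^{|e|}\leq2\exp(Kt),\qquad\Pr\bigl(|\{v\in e:t_v<t\}|\leq b\bigr)\lesssim\exp(-Kt).
\end{equation}

Call a set {\em $t$-red} if it is initially red and at most $b$ of its vertices have time less than $t$. For $f\in\cB$, define
\[ C_t(f)=\{z\in f:\mbox{some }e\in\cA\mbox{ has }e\cap f=\{z\}\mbox{ and }e\setminus\{z\}\mbox{ is $t$-red}\}.\]
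Let $\cE(f)$ be the event that at most $K$ members of $\cA$ disjoint from $f$ are initially red. Both $C_t(f)$ and $\cE(f)$ depend only on labels outside $f$.

\claim{7} For $0\leq t\leq p$,
\[ \sum_{f\in\cB}w(f)(1+t)^{|f|}\,\E\bigl(|C_t(f)|^2\,\one_{\cE(f)}\bigr)\lesssim k^{-\eta}K^2.\]

\pf Let $\cY$ be the family of $t$-red members of $\cA$, and let $X$ be their union. By (\ref{time}), the hypothesis of Claim 6 holds for some $\rho\lesssim\exp(-Kt)$.

Fix $f$ and the labels outside $f$. A vertex $z\in C_t(f)$ lies in $X$ if it is red and $t_z\geq t$, which has probability at least $1/3$. By Jensen's inequality,
\[ \E\bigl(|C_t(f)|^2\,\one_{\cE(f)}\bigr)\leq9\,\E\bigl(|f\cap X|^2\,\one_{\cE(f)}\bigr).\]
If $\cE(f)$ holds and $|\cY|>N$, then at least $N/2$ members of $\cY$ meet $f$. This has probability at most $(2\rho/N)\sum w(e)$, where the sum is over $e\in\cA$ meeting $f$. Using Claim 2(b) for this event and Claim 6 when $|\cY|\leq N$,
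\[ \sum_{f\in\cB}w(f)\,\E\bigl(|f\cap X|^2\,\one_{\cE(f)}\bigr)\lesssim K^2\cdot\frac{\rho M^2}{NL}+\rho M^2KL^{-3/2}=2\rho K^2\cdot\frac{M^2}{KL^{3/2}}.\]
The claim follows from (\ref{eta}) and (\ref{time}). $\bs$

\bigskip

We also need to know that the constraints which were set aside cause no trouble.

\claim{8} With probability $1-o(1)$, every coloring that differs from the initial coloring only at vertices of time at most $p$ satisfies all constraints in $\cD_0\cup\cD_1$.

\pf For a red constraint $e$ to be violated, each of its vertices must be initially red or have time at most $p$. Call this event $F_e$, and define it symmetrically for blue constraints. Then $\Pr(F_e)=w(e)(1+p)^{|e|}$, so Claim 2(d) deals with $\cD_0$.

Let $s(Y)$ be the number of initially red vertices in $Y$ minus the number of initially blue ones. The probability that $|s(Y)|>\frac12T\sqrt{|Y|}$ for some recorded pair $(Y,T)$ is at most
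\[ \sum_TM\exp(T^2/10)\cdot2\exp(-T^2/8)=o(1).\]
Suppose the red constraint $e$ was removed when $(Y,T)$ was recorded. Conditional on $F_e$, the initial colors are still independent. Those outside $e$ are uniform, and each vertex of $e$ is red with probability $1/(1+p)$. Hence $\E(s(Y)\mid F_e)\geq0.9\,T\sqrt{|Y|}$, and Hoeffding's inequality gives
\[ \Pr\Bigl(F_e\mbox{ and }|s(Y)|\leq\tfrac12T\sqrt{|Y|}\Bigr)\leq k^2w(e)\exp(-0.08\,\ell^2).\]
The same bound holds for blue constraints, and the sum over $\cD_1$ is $o(1)$. $\bs$

\subsection{Proof of Theorem \ref{main}}

Call $e\in\cA$ {\em violated} if it is initially red, and $f\in\cB$ {\em violated} if it is initially blue. An initially red vertex $v$ is {\em critical} if there is $f\in\cB$ containing $v$ such that $f\setminus\{v\}$ is initially blue. Critical blue vertices are defined symmetrically. The critical vertices of a violated $f\in\cB$ are exactly the members of $C_0(f)$. Let $\gamma=k^{-\eta/3}$. With probability $1-o(1)$:
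\begin{itemize}
\item[(i)] at most $K$ constraints are violated;
\item[(ii)] each violated constraint has at most $\gamma K$ critical vertices;
\item[(iii)] in each violated constraint, the $b+1$ earliest vertices have time at most $p$ and are not all critical.
\end{itemize}
Indeed, (i) fails with probability at most $M/K$. Since (i) implies $\cE(f)$ for all $f$, Claim 7 with $t=0$ shows that (i) holds and (ii) fails with probability $\lesssim k^{-\eta}/\gamma^2$. Criticality does not depend on the times. So by (\ref{time}), a violated constraint satisfying (ii) fails (iii) with conditional probability $\lesssim\exp(-Kp)+(2\gamma)^{b+1}\lesssim1/k$, and the expected number of violated constraints is at most $M$.

Assume (i)--(iii). In each violated constraint, select the earliest vertex which is not critical. Change the colors of all selected vertices simultaneously. These vertices have time at most $p$, so by Claim 8 and symmetry it remains to show that, with probability $1-o(1)$, no $f\in\cB$ ends up entirely blue.

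Suppose $f$ does, and let $R$ be its set of initially red vertices. Then $R\neq\emptyset$, since otherwise $f$ is violated and one of its vertices turns red. Every $z\in R$ was selected by some violated $e_z\in\cA$. In particular no vertex of $R$ is critical, so $|R|\geq2$. Let $u$ and $v$ be the two latest vertices of $R$, with $t=t_u<t_v\leq p$. Every vertex of $f\setminus\{u,v\}$ is initially blue or has time less than $t$. Moreover $e_z\cap f\subseteq R$, and $z$ is the earliest non-critical vertex of $e_z$. Therefore
\[ e_v\cap f=\{v\}\qquad\mbox{and}\qquad u\in e_u\cap f\subseteq\{u,v\}.\]
By (iii), both $e_u$ and $e_v$ are $t$-red. We bound the expected number of such configurations in two cases.

First suppose $e_u\cap f=\{u,v\}$. For fixed $e_u,f,u,v$, integrate over $t_u$ and $t_v$. By (\ref{time}), the probability is at most
\[ p\int_0^pw(e_u)\cdot4w(f)(1+t)^{|f|-2}\,\Pr\bigl(|\{z\in e_u\setminus f:t_z<t\}|\leq b\bigr)\,dt\lesssim p^2w(e_u)w(f).\]
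By Claim 2(b), the total is $\lesssim p^2M^2/L^2=\ell^2M^2/k^2=o(1)$, with a power of $k$ to spare.

Otherwise $e_u\cap f=\{u\}$. Then $u,v\in C_t(f)$, and $\cE(f)$ holds by (i). For fixed $t$, these conditions depend only on labels outside $f$. Inside $f$, the vertices $u$ and $v$ are red, and every other vertex satisfies a condition of probability $(1+t)/2$. By Claim 7, the expected number of triples $(f,u,v)$ is at most
\[ p\int_0^p\sum_{f\in\cB}w(f)(1+t)^{|f|-2}\,\E\bigl(|C_t(f)|^2\,\one_{\cE(f)}\bigr)\,dt\lesssim p^2K^2k^{-\eta}\lesssim k^{-\eta}.\]

So with probability $1-o(1)$ the final coloring satisfies every live constraint. Together with the partial coloring of Claim 2, it partitions the vertices of $H$ into two independent sets. \qed

\section{Concluding remarks}

$\bullet$ Theorem \ref{main} does not reach the order $k2^k$ suggested in~\cite{EL}, and the upper bound $O(k^22^k)$ is unchanged. We have not tried to optimize the exponent. The proof gains a factor $\sqrt L$ over the count $M^2/k$, and the size of $L$ is limited by the requirement $L^{10}\leq K$ in (\ref{third}). Intersections of size $j$ survive the partial coloring with probability at most $L^{-j}$, so a version of Claim 5 for $j$-tuples of vertices is a natural next step.

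\bigskip

$\bullet$ Radhakrishnan and Srinivasan~\cite{RS} also proved a local version of (\ref{rs}), in which only the number of edges meeting each edge is bounded. Our argument uses the total number of edges, for instance in (\ref{budget}), and does not give the following statement:

\begin{conj}
There is $c>1/2$ such that for large $k$, every $k$-uniform hypergraph in which each edge meets at most $k^c2^k$ others is $2$-colorable.
\end{conj}

\bigskip

$\bullet$ For a fixed number $r\geq3$ of colors, Cherkashin and Kozik~\cite{CK} showed that a $k$-uniform hypergraph which is not $r$-colorable has $\Omega((k/\log k)^{(r-1)/r}r^k)$ edges. Their obstruction is a chain of $r$ edges in which consecutive edges share one vertex. It would be interesting to know whether balancing gives a power improvement there as well.

\end{document}
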